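\documentclass[12pt]{article}
\title{Strong approximation and spinor genera\\ over affine curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\oo}{\mathcal O}\newcommand{\p}{\mathfrak p}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}\newcommand{\MM}{\mathfrak M}
\newcommand{\ho}{\hat{\mathcal O}}
\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\pf}{\noindent{\it Proof.} }
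\newcommand{\qed}{\mbox{$\Box$}\vspace{\baselineskip}}

\begin{document}
\maketitle

\begin{abstract}
We prove the Eichler--Kneser strong approximation theorem for quadratic
spaces of dimension at least nine over the function field of a curve over a
number field. Hence spinor norms decide the isometry and the representation
of indefinite lattices over $\QQ[t]$, and over every smooth affine curve over
a number field. The bound nine is sharp.
\end{abstract}

\section{Introduction and background to spinor genus theory}

Let $R$ be a Dedekind domain, let $M$ be an $R$-lattice on a quadratic space
$V$ and let $N$ be a lattice in $V$. To decide whether $M$ represents $N$ one
studies the set
$$X(M/N)=\{\sigma\in O^+(V)\mid N\subseteq\sigma M\}.$$
Over the integers of a number field this is done in two stages. The local
stage is the calculation of the spinor norms $\theta(X(M_\p/N_\p))$. It was
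carried out by Hsia, Shao and Xu [HSX] at the nondyadic primes and was
completed by Beli [Be] at the dyadic ones. The global stage is the theorem of
Eichler [E] and Kneser [Kn]: if $V$ is indefinite and $\dim V\geq3$, then
$\Spin(V)$ has strong approximation. This theorem identifies spinor genera
with classes, and so it turns the local formulas into a criterion for
representation.

The local stage has been studied over more general rings by Hu, Liu and Xu
[HLX]. The global stage is available over other Dedekind domains when $V$ is
isotropic, see [G, Corollary 5.11]. For anisotropic $V$ the classical proofs
depend on Dirichlet's unit theorem or on the finiteness of a volume, and they
break down when the residue fields are infinite. Hu, Liu and Tian [HLT]
developed genus theory over affine curves with strong approximation as a
hypothesis. They asked whether this hypothesis can fail for a space over
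$k(t)$ which is indefinite, in the sense that it is isotropic at infinity
[HLT, Remark 4.3].

We consider curves of arbitrary genus over a number field $k$. We prove that,
for $\dim V\geq9$, the group $\Spin(V)$ has strong approximation if and only
if $V$ is isotropic at one of the points at infinity (Theorem 7.1). When the
function field is real, as $\QQ(t)$ is, this applies to anisotropic spaces of
every dimension $\geq 9$. We know of no earlier proof of strong approximation
for an anisotropic group over such a field. In dimension eight the statement
is false for every $k$, and one indefinite spinor genus over $k[t]$ can contain
infinitely many classes (Theorem 8.1). This answers the question of [HLT] over
number fields. We do not determine which spaces of dimension $\leq8$ have
strong approximation.

As consequences we obtain Eichler's theorem and a representation criterion in
terms of relative spinor norms (Theorem 7.2). We also show that, on a curve
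with a totally imaginary point at infinity, every nonnegative regular function
is a sum of nine squares of regular functions (Corollary 7.5). The bounds of
[FRS] for sums of squares depend on the curve, and [HLT, Corollary 3.9]
assumes that the function field is nonreal.

Our approach is to construct integral rotations directly. The vectors of a
given length in a lattice, with a pole of order $\leq d$ at infinity, form a
variety $Y_d$ over $\QQ$ defined by quadratic equations. For large $d$ there
are about $\frac12\dim V$ variables for each equation. In \S\S2--3 we show
that the circle method applies to $Y_d$. Varieties of this kind were studied
over finite fields by Browning and Vishe [BV]. Systems of quadratic forms with
a number of variables linear in the number of equations were treated by Rydin
Myerson [RM] and, recently, by Kim and Yeon [KY]. Our systems contain forms of
bounded rank, and we derive a criterion suited to them from the decoupling
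theorem of Guo, Oh, Zhang and Zorin-Kranich [GOZZ]. In \S4 we produce smooth
local points on $Y_d$ by deforming a trivial solution, in the spirit of
Koll\'ar [Ko]. In \S5 we use $p$-adic density, for one prime $p$ at a time, to
prescribe congruences exactly. The passage to the whole adelic group in \S6
follows the pattern of Platonov's proof for number fields [PR, \S7.4].
\bigskip

We now fix the notation and state the results that we quote. For quadratic
spaces and lattices we follow [OM]. Spaces are nondegenerate, $Q(x)=B(x,x)$,
$\tau_x$ is the symmetry in $x$, $\theta$ is the spinor norm and $O'(V)$ is
its kernel in $O^+(V)$. The group $G=\Spin(V)$ is viewed inside the Clifford
algebra. Over any field its points map onto $O'(V)$, with kernel $\pm1$.

Let $k$ be a number field, $C$ a smooth projective geometrically connected
curve over $k$ and $F=k(C)$. By a point of $C$ we mean a closed point. For a
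point $w$ we denote by $F_w$, $\oo_w$, $\p_w$ and $\kappa_w$ the completion,
its valuation ring, the maximal ideal and the residue field. Thus $\kappa_w$
is a number field and $F_w\cong\kappa_w((\pi))$.

Let $S$ be a finite nonempty set of points, $R$ the ring of functions regular
outside $S$ and $\Ad^S$ the restricted product of the $F_w$ with $w\notin S$.
We say that $G$ has {\it strong approximation off $S$} if $G(F)$ is dense in
$G(\Ad^S)$. We say that $V$ is {\it indefinite} if $V_w$ is isotropic for some
$w\in S$. Once an $R$-lattice $M$ on $V$ is fixed, $G(\oo_w)$ denotes the
stabilizer of $M_w$ in $G(F_w)$.

All spaces of sections on $C$ are regarded as vector spaces over $\QQ$. For a
field $K\supseteq\QQ$ the subscript $K$ means base change from $\QQ$ to $K$.
So $C_K$ is a smooth curve, which need not be connected.

The first quoted result is due to Parimala and Suresh [PS1, PS2] and to Leep
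[L]. It includes the case $p=2$.

\begin{theorem}
Over the function field of a curve over a finite extension of $\QQ_p$, every
quadratic space of dimension $\geq9$ is isotropic.
\end{theorem}

The second one is classical. See [PR, \S7.2] and [G].

\begin{theorem}
If $V$ is an isotropic space of dimension $\geq5$ over a field $K$ of
characteristic $0$, then every proper normal subgroup of $\Spin(V)(K)$ is
central.
\end{theorem}

For the third one, let $\Phi=(\Phi_1,\ldots,\Phi_b)$ be integral quadratic
forms in $a$ variables. Put $\chi(t)=\exp(2\pi it)$ and
$$f(\alpha,\xi)=\sum_{x\in\ZZ^a\cap[0,P]^a}\chi(\alpha\cdot\Phi(x)+\xi\cdot x),
\qquad\alpha\in(\RR/\ZZ)^b,\ \xi\in(\RR/\ZZ)^a.$$
For subspaces $A\subseteq\RR^a$ and $\Omega\subseteq\RR^b$, consider the
codimension in $A$ of the common radical of the forms $(\alpha\cdot\Phi)|_A$
with $\alpha\in\Omega$. Let $\mathfrak d_{a',b'}$ be its minimum over all
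$A$ and $\Omega$ of dimensions $a'$ and $b'$. Then [GOZZ, Theorem 1.1 and
Corollary 2.1] give:

\begin{theorem}
For $s\geq2$ and $\epsilon>0$ we have
$\iint|f|^s\,d\alpha\,d\xi\ll P^{a+\gamma(s)+\epsilon}$, where
$$\gamma(s)=\max_{0\leq a'\leq a,\ 0\leq b'\leq b}
\Big((2a'-\mathfrak d_{a',b'})\frac{s-2}2-2(b-b')\Big).$$
\end{theorem}

\section{Rational zeros of systems of quadratic forms}

If $B:E\times E\to W$ is a symmetric bilinear map and $A,A'$ are subspaces of
$E$, we denote by $B(A,A')$ the span of all $B(x,x')$ with $x\in A$,
$x'\in A'$.

\begin{definition}
Let $\Phi:E\to W$ be a homogeneous quadratic map between finite dimensional
$\QQ$-spaces, with bilinear map $B$. We say that $\Phi$ is admissible if
$$\codim A+\codim A'>4\codim B(A,A')$$
for all subspaces $A,A'\subseteq E_\RR$ with $B(A,A')\neq W_\RR$.
\end{definition}

A zero of a polynomial map is called {\it smooth} if the differential at that
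zero is surjective.

\begin{lemma}
Let $\Phi:\QQ^a\to\QQ^b$ be admissible with integral coefficients, and put
$f^*(\alpha)=\sup_\xi|f(\alpha,\xi)|$. Then there is $\eta\in(0,1)$ such that
$$\int f^*(\alpha)^\eta\,d\alpha\ll P^{a\eta-2b+\epsilon}.$$
\end{lemma}
\pf Let $b'\geq1$, let $A,\Omega$ realize $\mathfrak d_{a',b'}$ and let
$A'\subseteq A$ be the common radical. Then $\Omega$ annihilates $B(A,A')$,
so $2(a-a')+\mathfrak d_{a',b'}>4b'$. These are finitely many strict
inequalities. Hence for some $\eta\in(0,1)$ the maximum which defines
$\gamma(2+\eta)$ is attained at $(a',b')=(a,0)$, and
$\gamma(2+\eta)=a\eta-2b$.

Let $H_\alpha$ be the Hessian matrix of $\alpha\cdot\Phi$, let $\|\cdot\|$ be
the distance to $\ZZ^a$ in the maximum norm and put
$$\nu(\alpha)=\#\{h\in\ZZ^a\mid|h|\leq P,\ \|H_\alpha h\|\leq P^{-1}\}.$$
By the pigeonhole principle, multiplying the two bounds by positive constants
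changes $\nu(\alpha)$ by a bounded factor. Weyl differencing [Bi, \S2] gives
\begin{equation}\label{weyl}
f^*(\alpha)^2\ll P^{a+\epsilon}\nu(\alpha).
\end{equation}
By Parseval's identity,
$\int|f(\alpha,\xi)|^4d\xi=\sum_h|\sum_x\chi(x\cdot H_\alpha h)|^2$, where
$x$ and $x+h$ lie in $[0,P]^a$. If $|h|\leq P/2$ and
$\|H_\alpha h\|\leq(10aP)^{-1}$, the inner sum has real part $\gg P^a$. Thus
$\int|f|^4d\xi\gg P^{2a}\nu(\alpha)\gg P^{a-\epsilon}f^*(\alpha)^2$. Since
$|f|^4\leq(f^*)^{2-\eta}|f|^{2+\eta}$, we get
$$\int|f(\alpha,\xi)|^{2+\eta}d\xi\gg P^{a-\epsilon}f^*(\alpha)^\eta.$$
We integrate over $\alpha$ and apply Theorem 1.3. \qed

\begin{proposition}
Suppose that $\Phi$ is admissible and has a smooth zero over every completion
of $\QQ$. Then, for every prime $p$, every smooth zero over $\QQ_p$ is a limit
of rational zeros.
\end{proposition}
\pf We may assume that $\Phi$ is integral and that the given $p$-adic zero
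$x_p$ lies in $\ZZ_p^a$. Fix $n\geq1$. Take a smooth real zero in
$(-\frac13,\frac13)^a$ and a $C^\infty$ function $\omega\geq0$ which is
positive at this zero and is supported in a small neighbourhood of it. Put
$$g(\alpha)=P^{-a}\sum_{x\equiv x_p\ ({\rm mod}\ p^n)}
\omega(x/P)\chi(\alpha\cdot\Phi(x)).$$
It suffices to prove that $\int g\neq0$ for some $P$. We expand $\omega$ and
the congruence condition in additive characters. Translating the box in $f$
by an integral vector amounts, in absolute value, to changing $\xi$. So
$g\ll P^{-a}f^*$.

For $1\leq L\leq P$ let $\MM(L)$ be the set of all $\alpha=r/q+\beta/P^2$
with $r\in\ZZ^b$, $q\leq L$ and $|\beta|\leq L$. We claim that
\begin{equation}\label{sup}
f^*(\alpha)\ll P^{a+\epsilon}L^{-1/(2b)}\quad\text{for }\alpha\notin\MM(L).
\end{equation}
This is Birch's argument. Put $Y=cL^{1/b}$, with $c$ a small constant. We may
assume that $Y\geq1$. By the shrinking lemma [D, Lemma 12.6], there are
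$\gg(Y/P)^a\nu(\alpha)$ vectors $h$ with $|h|\leq Y$ and
$\|H_\alpha h\|\leq YP^{-2}$. We have
$H_\alpha h=\sum\alpha_j\nabla\Phi_j(h)$. If these gradients are independent
for one such $h$, then Cramer's rule gives $\alpha\in\MM(L)$. So all these
$h$ lie in the locus where the gradients are dependent. This is a proper
subvariety, because there are smooth zeros. Hence their number is
$\ll Y^{a-1}$, so $\nu(\alpha)\ll P^a/Y$, and (\ref{weyl}) gives (\ref{sup}).

By (\ref{sup}) and Lemma 2.1, with $\delta=(1-\eta)/(2b)$,
\begin{equation}\label{minor}
P^{2b}\int_{\alpha\notin\MM(L)}|g|\ll P^\epsilon L^{-\delta}.
\end{equation}
Now let $L$ be a large integer and $P=L^{2b+4}$. The arcs of $\MM(2L)$ are
disjoint. Summing over residue classes, on them we get
$$g(r/q+\beta/P^2)=\mathcal S(r/q)I(\beta)+O(L^2/P).$$
Here $I(\beta)=\int\omega(x)\chi(\beta\cdot\Phi(x))dx$, and $\mathcal S(r/q)$
is the mean value over $\ZZ^a$ of $\chi(r\cdot\Phi(x)/q)$ times the indicator
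function of the congruence class. The error term contributes $O(L^{-1})$ to
$P^{2b}\int_{\MM(2L)}$. Therefore, by (\ref{minor}), the sum and integral of
$|\mathcal S(r/q)I(\beta)|$ over the reduced fractions and the $\beta$ with
$L<\max\{q,|\beta|\}\leq2L$ is $\ll L^{-\delta/2}$. It follows that
$\sum\mathcal S(r/q)$ and $\int I$ converge absolutely and that
$$P^{2b}\int g\longrightarrow\sum_{r/q\in(\QQ/\ZZ)^b}\mathcal S(r/q)
\int_{\RR^b}I(\beta)\,d\beta\qquad(L\to\infty).$$
The integral is the density at $0$ of the image of $\omega\,dx$ under the
submersion $\Phi$, so it is positive. The series is the absolutely convergent
product of the local densities. Each of them is positive by Hensel's lemma,
applied at a smooth zero. (See [Bi, \S\S6--7].) \qed

\section{Preliminary results on spaces of sections}

\begin{lemma}
Let $E=E_1\oplus\cdots\oplus E_n$, with $B(E_i,E_j)=0$ for $i\neq j$, and let
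$A,A'\subseteq E$. Then there are subspaces $A_j,A'_j\subseteq E_j$ such that
$B(A_j,A'_j)\subseteq B(A,A')$, $\sum\codim A_j=\codim A$ and
$\sum\codim A'_j=\codim A'$.
\end{lemma}
\pf Take the projections to $E_j$ of $A\cap(E_1\oplus\cdots\oplus E_j)$ and of
$A'\cap(E_j\oplus\cdots\oplus E_n)$. \qed

\begin{proposition}
Let $\cE$ be a vector bundle of rank $m\geq9$ on $C$, let $\cL$ be a line
bundle and let $B:\cE\times\cE\to\cL$ be a symmetric bilinear map. Assume that
$B$ is generically nondegenerate and has rank $\geq5$ on every fibre. Let
$\infty$ be a point and put
$$E_d=H^0(C,\cE(d\infty)),\qquad W_d=H^0(C,\cL(2d\infty)).$$
Then $Q:E_d\to W_d$ is admissible for all large $d$.
\end{proposition}
\pf We prove the inequality for complex subspaces. Over $\CC$ both $E_d$ and
$W_d$ split according to the components of $C_\CC$. By Lemma 3.1 we may work
on one component, of genus $g$, on which the divisor $\infty$ has degree
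$\delta>0$. Put $c=\codim A+\codim A'$ and $n=\codim B(A,A')$. We must prove
that $n=0$ or $c>4n$. Bounded will mean bounded independently of $d$, $A$ and
$A'$.

{\bf Step 1.} Choose line subbundles $\cA_1,\ldots,\cA_m$ of $\cE$ which
generically give an orthogonal splitting. The spaces $H^0(\cA_j(d\infty))$
have dimension $\delta d+O(1)$, while $\dim W_d=2\delta d+O(1)$. We intersect
$A$ and $A'$ with the sum of these spaces and apply Lemma 3.1. For some $j$
the codimensions of $A_j$ and $A'_j$ have sum $c_j\leq c/9$.

If $A_j$ and $A'_j$ are nonzero, then, by looking at the orders of vanishing
at one point, $\dim B(A_j,A'_j)\geq\dim A_j+\dim A'_j-1$. So $n\leq c_j+O(1)$.
If one of them is zero, then $c_j\geq\delta d-O(1)$, so
$n\leq\dim W_d\leq2c_j+O(1)$. In both cases $n\leq\frac29c+O(1)$. Since
$\frac29<\frac14$, we are done unless $c$, and hence $n$, is bounded. From
now on we assume this.

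{\bf Step 2.} We prove that $B(A,A')\supseteq H^0(\cL(2d\infty-Z))$ for an
effective divisor $Z$ of bounded degree. As $n$ is bounded, it suffices to
show that each linear form $\alpha$ on $W_d$ which vanishes on $B(A,A')$
vanishes on a space of this type.

On $H^0(\cA_1(d\infty))$ the form $\alpha\circ B$ has rank $\leq c$. Fix an
effective divisor $D$ of degree $2g$. The sections in the radical of this form
which vanish on $D$ form a subspace of bounded codimension. So its base
divisor $D'\geq D$ has bounded degree. Two general elements $s_1,s_2$ of this
subspace generate $\cA_1(d\infty-D')$ and give an exact sequence
$$0\to\oo(D')\to\cA_1(d\infty)^{\oplus2}\to\cA_1^{\otimes2}(2d\infty-D')\to0.$$
Since $H^1(\oo(D'))=0$, every section of the last sheaf is of the form
$s_1t_1+s_2t_2$. So $\alpha$ vanishes on $H^0(\cL(2d\infty-D'-Z_1))$, where
$Z_1$ is the divisor of zeros of $B:\cA_1^{\otimes2}\to\cL$.

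{\bf Step 3.} For large $d$ the restrictions of $E_d$ and $W_d$ to $Z$ are
surjective. By Step 2 we may replace $A$ and $A'$ by their images in
$\cE|_Z$. This preserves $n$ and does not increase $c$. At a point $z$ of
multiplicity $\ell$ in $Z$, the form $B$ can be diagonalized over
$\CC[\pi]/\pi^\ell$, and five of the diagonal entries are units. We apply
Lemma 3.1 to the resulting splitting of $\cE|_Z$. For each $z$ we keep, among
those five summands, one for which the sum $c_z$ of the two codimensions is
least. Then $5\sum c_z\leq c$.

Consider the two corresponding subspaces of $\CC[\pi]/\pi^\ell$. The sets of
orders of their elements omit $c_z$ values of $[0,\ell)$ in all. An integer
$j$ with $c_z\leq j<\ell$ is a sum of two nonnegative integers in $j+1>c_z$
ways, so it is the order of a product. Hence $n\leq\sum c_z\leq c/5$. \qed

\section{The set of vectors of a given length}

In this section and the next one $\dim V=m\geq9$, $S=\{\infty\}$ and
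$V_\infty$ is isotropic.

\begin{definition}
A lattice over $\oo_w$ is wide if its first Jordan component has rank $\geq5$.
\end{definition}

A space over $F_w$ carries a wide lattice iff it has a diagonalization in
which five entries have orders of the same parity. If $L$ is wide, so is
$\p_w^jL$ for all $j$.

\begin{lemma}
There is $e\in V$, with $Q(e)\neq0$, such that $U=e^\perp$ carries a wide
lattice at every point. At $\infty$ this lattice can be chosen so that its
first Jordan component splits a hyperbolic plane.
\end{lemma}
\pf Outside a finite set $\Sigma\ni\infty$ the space $V_w$ carries a
unimodular lattice. Its intersection with any hyperplane has a reduction of
rank $\geq m-2$, so at these points there is no condition on $e$.

For $w\in\Sigma$ we diagonalize $V_w$. Five entries have orders of the same
parity, and we let $e_w$ be one of the remaining basis vectors. At $\infty$ we
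first split off a hyperbolic plane and diagonalize its complement. Four
entries of the complement have orders of the same parity, and the plane can be
diagonalized with entries of this parity. Again $e_\infty$ is one of the
remaining basis vectors. Take $e\in V$ close to $e_w$ for all $w\in\Sigma$.
Then $U_w\cong e_w^\perp$ by Witt's theorem. \qed

Scaling $Q$ does not change $G$. So we may fix a wide lattice $\cE_\infty$ on
$V_\infty$, of scale $\cL_\infty=\oo_\infty$, and vectors
$$u_0,u_1\in\cE_\infty\cap U_\infty,\qquad Q(u_0)=Q(u_1)=0,\quad B(u_0,u_1)=1.$$
We also fix an $R$-lattice $M$ on $V$ and a finite set $T_0\not\ni\infty$ such
that, for $w\notin T_0\cup\{\infty\}$, $M_w$ is unimodular, $e\in M_w$ and
$Q(e)\in\oo_w^\times$.

Let $v\notin T_0\cup\{\infty\}$. Let $T\supseteq T_0$ be a finite set which
contains neither $v$ nor $\infty$, and for $w\in T$ let $H_w$ be an open
subgroup of $G(F_w)$. Our aim is to construct many elements of
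$$\Gamma=\{\gamma\in G(F)\mid\gamma\in H_w\text{ for }w\in T,\
\gamma\in G(\oo_w)\text{ for }w\notin T\cup\{\infty\}\}.$$
If $Q(e+y)=Q(e)$, we put $\gamma_y=(e+y)e/Q(e)=1+ye/Q(e)$. This is an element
of $G$ lying over $\tau_{e+y}\tau_e$.

Fix $i\geq1$. For $w\neq\infty$ we define a wide lattice $\cE_w$ on $V_w$, of
scale $\cL_w$. If $w\notin T\cup\{v\}$, we take $\cE_w=M_w$. Otherwise we take
$$\cE_w=\cL_wQ(e)^{-1}e\perp L_w,$$
where $L_w$ is a wide lattice on $U_w$ of scale $\cL_w\subseteq Q(e)\p_w$. At
$v$ we choose $L_v=\p_v^i(M_v\cap U_v)$, so $\cL_v=\p_v^{2i}$. At $w\in T$ we
choose $L_w$ so small that $\gamma_y\in H_w$ whenever $y\in\cE_w$ and
$Q(e+y)=Q(e)$.

These lattices and ideals define bundles $\cE$ and $\cL$ as in Proposition
3.2. Let $E=\bigcup E_d$ and $W=\bigcup W_d$. For large $d$ we have the map
$$\Phi:E_d\to W_d,\qquad\Phi(y)=Q(e+y)-Q(e)=Q(y)+2B(e,y).$$
Its zero set is denoted by $Y_d$. By construction, $\gamma_y\in\Gamma$ for all
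$y\in Y_d(\QQ)$.

If $K\supseteq\QQ$, $y\in E_K$ and $\Phi(y)=0$, then
\begin{equation}\label{grad}
B(e+y,E_K)=W_K.
\end{equation}
This is checked locally. Over $T\cup\{v\}$ the coefficient of $e$ in $e+y$ is
a unit, so the summand $\cL_wQ(e)^{-1}e$ already gives all of $\cL_w$. At the
other points $e+y$ is an integral vector and $Q(e+y)$ is a unit.

Let $\pi$ be a uniformizer at $\infty$ and let $\ho$ be the product of the
completed local rings of $C_K$ at the points over $\infty$. Put
$\hat F=\ho[\pi^{-1}]$ and $\hat\cE=\cE_\infty\otimes\ho$. We call
$u\in\hat\cE$ {\it good} if $Q(u)=0$ and $B(u,\hat\cE)=\ho$. Among isotropic
vectors this is an open condition. Both $u_0$ and $u_1$ are good.

\begin{lemma}
Let $K=\QQ$ or $\QQ_p$. Let $y\in E_K$, with $\Phi(y)=0$, and suppose that
$x=e+y$ is orthogonal to a good vector $u$. Then there is $d_0$ such that, for
every $d\geq d_0$ and every completion $K'\supseteq K$ of $\QQ$, $y$ is a
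limit of smooth points of $Y_d(K')$.
\end{lemma}
\pf Let $J=\{\eta\in E_K\mid B(x,\eta)=0\}$. This is a projective
$R_K$-module, and $\hat J=J\otimes\hat F$ is the orthogonal complement of $x$
over $\hat F$.

{\bf Step 1.} At each point over $\infty$, the isotropic lines of $\hat J$
form a smooth quadric of positive dimension. The function field of the
corresponding component of $C_K$ contains no open subset of its completion.
So, after moving $u$ slightly among the isotropic vectors of $\hat J$, we may
assume that at none of these points is the line of $u$ defined over the
function field.

Then $B(u,J)$ is dense in $\hat F$. Otherwise a nonzero continuous $K$-linear
form on $\hat F$ vanishes on it. Such a form is $f\mapsto\sum{\rm Res}(f\omega)$,
with $\omega$ a nonzero formal differential, the residues being traced down to
$K$. By Serre duality, $B(u,\cdot)\omega$ then comes from a homomorphism
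$J\to\Omega^1_{R_K}$. At a point where $\omega\neq0$ this means that the line
of $u$ is defined over the function field, which we have excluded.

{\bf Step 2.} For a sufficiently large $c\geq1$ there is a lattice
$\Lambda=(\ho u+\ho u')\perp\Lambda_0$ on $\hat J$ with
$$Q(u')=0,\quad B(u,u')=\pi^c,\quad B(\Lambda,\Lambda)\subseteq\pi^c\ho,\quad
\ho u'+\Lambda_0\subseteq\pi\hat\cE.$$
Put
$$J_d=J\cap\pi^{-d}\Lambda,\qquad E'_d=E_K\cap\pi^{c-d}\hat\cE,\qquad
W'_d=W_K\cap\pi^{c-2d}\ho.$$
There are constants $c_1$ and $c_3\geq c_2$, independent of $d$, such that:

(a) $B(x,E'_d)\supseteq W_K\cap\pi^{c_1-d}\ho$ for all large $d$.

(b) $\hat J=J+\pi^{-c_2}\Lambda$.

(c) $\pi^{c-c_2}\ho\subseteq B(u,J_{c_3})+\pi^{c_1}\ho$.

\noindent Indeed, by (\ref{grad}), $B(x,\cdot)$ maps the sheaf
$\cE_K(-c\infty)$ onto a twist of $\cL_K$ by a divisor supported over
$\infty$. So (a) follows from Serre's vanishing theorem, as does (b). For (c)
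we use Step 1 and the fact that $\pi^{c-c_2}\ho$ is finite dimensional modulo
$\pi^{c_1}\ho$. From now on $d$ is large.

{\bf Step 3.} By (b), there is $\eta_0=\pi^{-d}u+\zeta\in J$ with
$\zeta\in\pi^{-c_2}\Lambda$. By (c), after subtracting an element of
$J_{c_3}$, we may assume instead that
$$\zeta\in\pi^{-c_3}\Lambda,\qquad B(u,\zeta)\in\pi^{c_1}\ho.$$
Then $Q(\eta_0)=2\pi^{-d}B(u,\zeta)+Q(\zeta)\in W_K\cap\pi^{c_1-d}\ho$. By
(a), there is $\sigma_0\in E'_d$ with $Q(\eta_0)+2B(x,\sigma_0)=0$.

We claim that
\begin{equation}\label{onto}
B(\eta_0,J_d)+B(x,E'_d)=W'_d.
\end{equation}
The inclusion $\subseteq$ is clear. Let $f\in W'_d$. We have
$B(\eta_0,\pi^{-d}\Lambda)=\pi^{c-2d}\ho$. So, by (b), after subtracting an
element of $B(\eta_0,J_d)$ we may assume that $f\in\pi^{c-c_2-d}\ho$. For
$\eta\in J_{c_3}$ we have $B(\zeta,\eta)\in\pi^{c-2c_3}\ho$, and so
$B(\eta_0,\eta)\equiv\pi^{-d}B(u,\eta)$ modulo $\pi^{c_1-d}\ho$. By (c), we
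may now assume that $f\in\pi^{c_1-d}\ho$. Then (a) applies.

{\bf Step 4.} Consider the maps $\Psi_t:J_d\oplus E'_d\to W'_d$,
$$\Psi_t(\eta,\sigma)=Q(\eta)+2B(x,\sigma)+2tB(\eta,\sigma)+t^2Q(\sigma).$$
For $t\neq0$ we have
$\Psi_t(\eta,\sigma)=t^{-2}\Phi(y+t\eta+t^2\sigma)$. By Step 3,
$(\eta_0,\sigma_0)$ is a smooth zero of $\Psi_0$. So far everything is
defined over $K$. We extend scalars to $K'$ and use the implicit function
theorem. For small $t\in K'$ we get smooth zeros $(\eta_t,\sigma_t)$ of
$\Psi_t$ which tend to $(\eta_0,\sigma_0)$. Then
$y_t=y+t\eta_t+t^2\sigma_t$ lies in $Y_d(K')$ and tends to $y$.

Let $t\neq0$ be small. The differential of $\Phi$ at $y_t$ is
$2B(e+y_t,\cdot)$, and its image contains $W'_d$. Modulo $\pi\hat\cE$, the
vector $\pi^d(e+y_t)$ is a unit multiple of $u$. Since $u$ is good,
$B(e+y_t,\pi^{-d}\hat\cE)=\pi^{-2d}\ho$. For large $d$ the space $E_d$ maps
onto $\pi^{-d}\cE_\infty/\pi^{c-d}\cE_\infty$. So the image of the
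differential also maps onto $\pi^{-2d}\ho/\pi^{c-2d}\ho$. Hence it is all of
$W_d\otimes K'$, and $y_t$ is smooth. \qed

\begin{corollary}
Let $y\in E_{\QQ_p}$ satisfy the hypothesis of Lemma 4.2. Then, for large $d$,
$y$ is a $p$-adic limit of points of $Y_d(\QQ)$.
\end{corollary}
\pf The vector $e$ is orthogonal to $u_0$. So Lemma 4.2 applies to $K=\QQ$ and
the zero $0$ of $\Phi$. Hence, for every large $d$, $Y_d$ has smooth points
over all completions of $\QQ$.

The homogeneous map $(y',z)\mapsto Q(y')+2zB(e,y')$ on $E_d\oplus\QQ$ is
admissible. To see this, intersect the two subspaces with $E_d\otimes\RR$ and
use Proposition 3.2. A smooth point $y'$ of $Y_d$ gives a smooth zero $(y',1)$
of this map. By Proposition 2.2, every smooth point of $Y_d(\QQ_p)$ is a limit
of rational points. By Lemma 4.2, so is $y$. \qed

\section{The closure of $\Gamma$ at $v$}

Let $\pi_v$ be a uniformizer at $v$. We denote by $\bar M$ and $\bar U$ the
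reductions of $M_v$ and $M_v\cap U_v$, so $\bar M=\kappa_v\bar e\perp\bar U$.
We have a $\QQ$-linear map
$$\psi:E\to\bar U,\qquad\psi(y)=\pi_v^{-i}y\bmod\p_vM_v.$$

\begin{lemma}
Let $K=\QQ_p$. The elements $\psi(y)$, where $y\in E_K$ satisfies the
hypothesis of Lemma 4.2, generate the additive group $\bar U_K$.
\end{lemma}
\pf The space $\bar U_K$ has rank $\geq8$ over a product of $p$-adic fields.
So it contains orthogonal vectors $a_1,a_2$ with $Q(a_j)=-Q(\bar e)$, and
$\bar U_K=a_1^\perp+a_2^\perp$. Thus it is enough to find $y$ with
$\psi(y)=b$ when $b\in\bar U_K$ is orthogonal to some $a\in\bar U_K$ with
$Q(\bar e+a)=0$.

By Theorem 1.1, $V$ is isotropic over the function field of every component of
$C_K$. Hence its cone of nonzero isotropic vectors is rational and has weak
approximation. So we find an isotropic vector $u$, defined over these function
fields, which is close to $u_1$ over $\infty$ and which is integral with
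reduction $\bar e+a$ over $v$. Then $u$ is good, $B(u,u_0)\in\ho^\times$, and
$\beta=B(u,e)$ is a unit over $v$. In particular, $\beta$ is nonzero on every
component.

For $z$ orthogonal to $u$ and $e$ we have the Eichler transformation
$$\rho(x)=x+\frac{B(x,u)}\beta z-\frac{B(x,z)}\beta u
-\frac{Q(z)B(x,u)}{2\beta^2}u.$$
Choose $z_0$, defined over the same function fields, which is orthogonal to
$u$ and $e$, is integral with reduction $b$ over $v$, and has $Q(z_0)\neq0$ on
every component. We take $z=sz_0$, with $s\in R_K$, and put
$$y=\rho(e)-e=sz_0-s^2\frac{Q(z_0)}{2\beta}u.$$
Then $\Phi(y)=0$. We require that $s\equiv\pi_v^i\pmod{\pi_v^{i+1}}$. We also
require that $s$ vanish to high order at the finitely many other points of
${\rm Spec}\,R_K$ at which $z_0$ or $Q(z_0)u/\beta$ is not in $\cE_K$. Then
$y\in E_K$ and $\psi(y)=b$.

By the Riemann--Roch theorem, $s$ can in addition have poles of arbitrarily
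large order at all points over $\infty$. As these orders grow,
$$-\frac{2\beta^2}{s^2Q(z_0)B(u_0,u)}\rho(u_0)\longrightarrow u.$$
So a multiple of $\rho(u_0)$ is good. It is orthogonal to $\rho(e)=e+y$. \qed

\begin{corollary}
The set $\bigcup_d\psi(Y_d(\QQ))$ generates the additive group $\bar U$.
\end{corollary}
\pf Let $\Delta$ be the subgroup generated. By Lemma 5.1 and Corollary 4.3,
$\Delta$ is dense in $\bar U\otimes\QQ_p$ for every $p$. In particular, it
contains a $\ZZ$-lattice $\Delta_0$ which spans $\bar U$. The torsion group
$\bar U/\Delta_0$ is the direct sum of its primary components
$(\bar U\otimes\QQ_p)/(\Delta_0\otimes\ZZ_p)$. By density, $\Delta/\Delta_0$
projects onto each of them. A torsion group is the sum of its own primary
components, so $\Delta=\bar U$. \qed

For $j\geq1$ let $G_j$ be the group of elements of $G(F_v)$ which are
congruent to $1$ modulo $\p_v^j$ in the Clifford algebra of $M_v$. These open
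subgroups form a basis of neighbourhoods of $1$.

\begin{proposition}
The closure of $\Gamma$ in $G(F_v)$ contains $G_2$.
\end{proposition}
\pf The map $\gamma\mapsto\pi_v^{-j}(\gamma-1)$ identifies $G_j/G_{j+1}$ with
the Lie algebra $\mathfrak g=\bar U\bar e\oplus\bigwedge^2\bar U$ of
$\Spin(\bar M)$, and commutators correspond to brackets. Let
$\mathfrak g_j\subseteq\mathfrak g$ be the image of $\Gamma\cap G_j$. It is an
additive subgroup.

If $y\in Y_d(\QQ)$, then $\gamma_y\in\Gamma\cap G_i$ and its image is
$\psi(y)\bar e/Q(\bar e)$. By Corollary 5.2,
$\mathfrak g_i\supseteq\bar U\bar e$. The group $\Gamma$ does not depend on
$i$, so this holds for every $i\geq1$. For $a,b\in\bar U$ we have
$[a\bar e,b\bar e]=-Q(\bar e)(ab-ba)$, and these elements generate
$\bigwedge^2\bar U$ additively. Since
$[\mathfrak g_1,\mathfrak g_{j-1}]\subseteq\mathfrak g_j$, we get
$\mathfrak g_j=\mathfrak g$ for all $j\geq2$. By induction,
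$G_2\subseteq\Gamma G_j$ for all $j$. \qed

\section{Two reduction steps}

In this section $\dim V\geq5$. The first step deals with finitely many points
at a time.

\begin{lemma}
For every finite set of points $T$, $G(F)$ is dense in $\prod_{w\in T}G(F_w)$.
\end{lemma}
\pf Fix $w\in T$. Let $D\subseteq G(F_w)$ be the subgroup generated by the
Clifford products $\lambda^{-1}x_1x_2x_3x_4$, with $x_j\in V_w$ and
$\lambda^2=\prod Q(x_j)\neq0$.

If $V'\subseteq V$ is a quaternary subspace, then $\Spin(V')$ is the Weil
restriction of the norm one quadric of a quaternion algebra. So it is a
rational variety and has weak approximation. A generator of $D$ is a limit of
generators for which the $x_j$ span a nondegenerate quaternary subspace of
$V_w$. An orthogonal basis of this subspace can be approximated by orthogonal
vectors of $V$, which, after multiplication by scalars of $F_w$ close to $1$,
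have the same lengths. Hence the closure of $G(F)$ contains $D$, placed at
$w$. It remains to prove that $D=G(F_w)$. Since $-1\in D$, it suffices to show
that the image $\bar D$ of $D$ is $O'(V_w)$.

The group $\bar D$ is normal in $O(V_w)$. Modulo $\bar D$ the symmetries
commute, and $\tau_x$ depends only on the square class of $Q(x)$. Moreover,
$\tau_{x_1}\tau_{x_2}\tau_{x_3}$ is congruent to one symmetry if $V_w$
represents $Q(x_1)Q(x_2)Q(x_3)$. It is enough to show that every
$\sigma\in O'(V_w)$ is congruent to a product of at most four symmetries. If
$V_w$ is isotropic, this is now clear.

If $V_w$ is anisotropic, then $V_w=V_1\perp V_2$, where the nonzero values of
$V_1$ have even order and those of $V_2$ have odd order. Every value of $V_w$
is a value of $V_1$ or of $V_2$. So $\sigma\equiv\sigma_1\sigma_2$, with
$\sigma_j\in O(V_j)$. Since $\theta(\sigma)$ has even order, $\sigma_2$ is a
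rotation, and then so is $\sigma_1$. If $\dim V_j\leq3$, then $\sigma_j$ is a
product of at most two symmetries. If $\dim V_j\geq4$, then, by the
Hasse--Minkowski theorem over $\kappa_w$, the nonzero values of the residue
form of $V_j$ are restricted only by their signs at the real places where it
is definite. So a product of three values of $V_j$ is a value of $V_j$, and
$\sigma_j$ is congruent to a product of at most two symmetries. \qed

The second step removes the poles which the first one introduces.

\begin{lemma}
Let $\bar G$ be the closure of $G(F)$ in $G(\Ad^S)$. Suppose that for almost
all $v$ it contains an open subgroup of the factor $G(F_v)$. Then
$\bar G=G(\Ad^S)$.
\end{lemma}
\pf The closed subgroup $\bar G\cap G(F_v)$ is normalized by $G(F)$. By Lemma
6.1, it is normal in $G(F_v)$. By Theorem 1.2, there is a finite set $T_1$
such that, for $v\notin S\cup T_1$, $M_v$ is unimodular and $\bar G$ contains
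$G(F_v)$ whenever $V_v$ is isotropic. If $v\notin S\cup T_1$ and $V_v$ is
anisotropic, then $M_v=\{x\mid Q(x)\in\oo_v\}$, so $G(F_v)=G(\oo_v)$.

Consider a nonempty open set
$\mathcal U=\prod_{w\in T}\mathcal U_w\times\prod_{w\notin S\cup T}G(\oo_w)$,
with $T\supseteq T_1$. By Lemma 6.1, there is $\gamma\in G(F)$ which lies in
$\mathcal U_w$ for all $w\in T$. There are finitely many $v\notin S\cup T$
with $\gamma\notin G(\oo_v)$, and $V_v$ is isotropic at each of them. So
$\bar G$ contains the element $h$ which is $\gamma^{-1}$ at these points and
$1$ elsewhere. Then $\gamma h\in\bar G\cap\mathcal U$. \qed

\section{Main results}

We return to an arbitrary finite nonempty set $S$.

\begin{theorem}
Let $F$ be the function field of a curve over a number field and let $V$ be a
quadratic space over $F$ with $\dim V\geq9$. Then $\Spin(V)$ has strong
approximation off $S$ if and only if $V_w$ is isotropic for some $w\in S$.
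\end{theorem}
\pf Suppose that $V_\infty$ is isotropic for some $\infty\in S$. The
projection $G(\Ad^{\{\infty\}})\to G(\Ad^S)$ is continuous and surjective, so
we may assume that $S=\{\infty\}$. Let $v\notin T_0\cup\{\infty\}$.
Proposition 5.3 holds for all choices of $T$ and of the groups $H_w$. This
means that the closure of $G(F)$ contains the subgroup $G_2$ of the factor
$G(F_v)$. Now we apply Lemma 6.2.

Conversely, suppose that $V_w$ is anisotropic for all $w\in S$. At these
points $O(V_w)$ preserves the lattice $\{x\mid Q(x)\in\oo_w\}$. So the
elements of $O(M)$ are global endomorphisms of one vector bundle on $C$. Such
an endomorphism is the identity if it is congruent to the identity to a high
enough order at a given point. Hence some infinite open subgroup of
$G(\Ad^S)$ meets $G(F)$ inside $\{\pm1\}$, and $G(F)$ is not dense. \qed

Spinor norms are regarded as subsets of the multiplicative group. We define
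$X(M_w/N_w)$ as in \S1, without assuming that $N_w\subseteq M_w$.

\begin{theorem}
Let $M$ be an $R$-lattice on an indefinite space $V$, with $\dim V\geq9$.

(i) The proper spinor genus of $M$ is its proper class.

(ii) For every $R$-lattice $N$ in $V$ we have
$$\theta(X(M/N))=\theta(O^+(V))\cap\bigcap_{w\notin S}\theta(X(M_w/N_w)).$$
In particular, $N$ is contained in a lattice of the proper class of $M$ iff
this intersection is nonempty.
\end{theorem}
\pf Let $\sigma_w\in O'(V_w)$ for $w\notin S$, with $\sigma_wM_w=M_w$ for
almost all $w$. We lift $(\sigma_w)$ to $G(\Ad^S)$ and apply Theorem 7.1. We
get $\sigma\in O'(V)$ with $\sigma M_w=\sigma_wM_w$ for all $w\notin S$. This
is (i).

In (ii) the inclusion $\subseteq$ is clear. Suppose that $\rho\in O^+(V)$ and
that for each $w\notin S$ there is $\rho_w\in X(M_w/N_w)$ with
$\theta(\rho_w)=\theta(\rho)$. For almost all $w$ we have
$N_w\subseteq M_w=\rho M_w$, and there we take $\rho_w=\rho$. We apply the
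first paragraph to $\sigma_w=\rho^{-1}\rho_w$. Then
$\rho\sigma M_w=\rho_wM_w\supseteq N_w$ for all $w\notin S$. So
$\rho\sigma\in X(M/N)$, and its spinor norm is $\theta(\rho)$. \qed

To get a Hasse principle from (ii) we need the spinor norms of local spaces.

\begin{lemma}
If $U$ is a space of dimension $\geq5$ over $F_w$, then $\theta(O^+(U))$ is
the group of those $\lambda\in F_w^\times$ which are positive at every
ordering of $F_w$ at which $U$ is definite.
\end{lemma}
\pf Spinor norms have this property. Conversely, let $\lambda$ have it. We may
assume that $U$ is anisotropic. After scaling, $U=U_1\perp\pi U_2$, with
$U_1,U_2$ defined over $\kappa_w$ and $\dim U_1\geq3$. Each real place of
$\kappa_w$ extends to two orderings of $F_w$, which differ in the sign of
$\pi$.

If $U_2=0$, then $U_1$ is definite at some real place, so $\ord\lambda$ is
even. If $U_2\neq0$, there are spinor norms of odd order. So in both cases we
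may assume that $\lambda\in\kappa_w$. Suppose that $\lambda<0$ at a real
place. Then $U$ is not definite at either ordering above it, so $U_1$ or $U_2$
takes values of both signs there. By weak approximation, a product of two
values of that form is negative at this place and positive at all other real
places. Multiplying by such products, we make $\lambda$ totally positive. Then
$\lambda\in\theta(O^+(U_1))$ by [OM, 101:8]. \qed

\begin{corollary}
Let $M$ be as in Theorem 7.2 and let $N$ be a lattice with $V=FN\perp U$,
$\dim U\geq5$. Suppose that $V$ is definite at every ordering of $F$ at which
$U$ is definite. If $M_w$ represents $N_w$ for all $w\notin S$, then $M$
represents $N$.
\end{corollary}
\pf By Witt's theorem, and by using a symmetry of $U_w$ if necessary,
$X(M_w/N_w)\neq\emptyset$. This set is stable under left multiplication by
$O^+(U_w)$. By Lemma 7.3, $\theta(O^+(U_w))=\theta(O^+(V_w))$. Hence
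$1\in\theta(X(M_w/N_w))$ for all $w\notin S$, and Theorem 7.2(ii) applies.
\qed

The next result is a theorem of Cassels--Pfister type for curves of arbitrary
genus.

\begin{corollary}
Suppose that $\kappa_w$ is totally imaginary for some $w\in S$.

(i) Let $m\geq\max\{9,n+5\}$. If a nondegenerate quadratic form in $n$
variables over $R$ is a sum of $m$ squares of linear forms over $F$, then it
is a sum of $m$ squares of linear forms over $R$.

(ii) Every element of $R$ which is nonnegative at all orderings of $F$ is a
sum of nine squares in $R$.
\end{corollary}
\pf (i) Let $M=R^m$, with the sum of squares. By hypothesis, $FM$ is isotropic
at a point of $S$, and we may view the given form as a lattice $N$ in $FM$.
The space $FM$ is definite at all orderings. For $w\notin S$ the lattice $N_w$
is contained in an $\oo_w$-maximal lattice, which is isometric to $M_w$. (This
is [OM, 91:2], whose proof does not use the finiteness of the residue field.)
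So Corollary 7.4 applies.

(ii) By Artin's theorem the element is a sum of squares in $F$. By
Colliot-Th\'el\`ene's appendix to [Ka], seven squares suffice in $F$. Now we
use (i). \qed

\section{Appendix}

We show that the bound $\dim V\geq9$ in Theorems 7.1 and 7.2(i) cannot be
lowered. The obstruction comes from a prime of $k$, where Theorem 1.1 is no
longer available.

\begin{theorem}
For every number field $k$ there is an indefinite lattice of rank $8$ over
$k[t]$ whose proper spinor genus contains infinitely many isometry classes. In
particular, its spin group does not have strong approximation off $\infty$.
\end{theorem}
\pf Let $\mathfrak q$ be a nondyadic prime of $k$, with residue field
$\mathbb F$. Let $\varpi\in k$ be a uniformizer at $\mathfrak q$ and let
$a\in k$ be a $\mathfrak q$-unit which is not a square in $\mathbb F$. Put
$$h=t^2-t,\qquad\varphi=\langle1,-a,-h,ah\rangle,\qquad
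M=\varphi\perp\varpi\varphi,\qquad V=k(t)M.$$
Since $h$ is a square in $k((1/t))$, $V$ is indefinite.

Let $\nu$ be the Gauss extension of the $\mathfrak q$-adic valuation to
$k(t)$. The reduction of $\varphi$ is anisotropic over $\mathbb F(t)$, because
it is so over $\mathbb F((t))$. Hence $\nu(Q(x))\geq0$ iff all coordinates of
$x$ have $\nu\geq0$. It follows that the matrix entries of every
$\sigma\in O(M)$ are polynomials with $\mathfrak q$-integral coefficients.

Let $v$ be the point $t=9/8$, with uniformizer $\pi$. We have
$h(9/8)=(3/8)^2$, so $M_v$ is unimodular and its reduction $\bar M=k^8$ is
hyperbolic. By the above, $O(M)$ acts on $\bar M$ by $\mathfrak q$-integral
matrices, so it preserves the $\mathfrak q$-adic maximum norm.

For $z\in\bar M$ with $Q(z)=1$ let $M_z\subset M$ be the preimage of $kz$. The
group $O'(\bar M)$ is transitive on these vectors, because $z^\perp$ is
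isotropic. It lifts to $O'(V_v)\cap O(M_v)$. So all $M_z$ lie in one proper
spinor genus.

The lattice $L=(M_z)_v$ is the orthogonal sum of a unimodular and a
$\p_v^2$-modular lattice, and
$$M_v=L+\pi^{-1}\{x\in L\mid B(x,L)\subseteq\p_v^2\}.$$
Hence an isometry $M_z\to M_{z'}$ belongs to $O(M)$ and sends $z$ to $\pm z'$.
So $z$ and $z'$ have the same $\mathfrak q$-adic norm. Since $\bar M$ is
hyperbolic, this norm is unbounded on the vectors with $Q(z)=1$. Thus there
are infinitely many classes. The last assertion follows, because the proof of
Theorem 7.2(i) uses nothing but strong approximation. \qed

{\bf References}
\bigskip

[Be] C. N. Beli, {\it Relative integral spinor norm groups over dyadic local
fields}, (2026), arXiv:2603.01671.

[Bi] B. J. Birch, {\it Forms in many variables}, Proc. Roy. Soc. London Ser. A
265 (1962), 245--263.

[BV] T. D. Browning and P. Vishe, {\it Rational curves on smooth hypersurfaces
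of low degree}, Algebra Number Theory 11 (2017), 1657--1675.

[D] H. Davenport, {\it Analytic methods for Diophantine equations and
Diophantine inequalities}, second edition, Cambridge University Press (2005).

[E] M. Eichler, {\it Quadratische Formen und orthogonale Gruppen}, Springer
(1952).

[FRS] J. F. Fernando, J. M. Ruiz and C. Scheiderer, {\it Sums of squares of
linear forms}, Math. Res. Lett. 13 (2006), 947--956.

[G] P. Gille, {\it Le probl\`eme de Kneser--Tits}, Ast\'erisque 326 (2009),
39--81.

[GOZZ] S. Guo, C. Oh, R. Zhang and P. Zorin-Kranich, {\it Decoupling
inequalities for quadratic forms}, Duke Math. J. 172 (2023), 387--445.

[HSX] J. S. Hsia, Y. Y. Shao and F. Xu, {\it Representations of indefinite
quadratic forms}, J. Reine Angew. Math. 494 (1998), 129--140.

[HLT] Y. Hu, J. Liu and Y. Tian, {\it Strong approximation and Hasse principle
for integral quadratic forms over affine curves}, (2023), arXiv:2312.08849.

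[HLX] Y. Hu, J. Liu and F. Xu, {\it Integral Springer theorem for quadratic
lattices under base change of odd degree}, (2024), arXiv:2410.10311.

[Ka] K. Kato, {\it A Hasse principle for two dimensional global fields}, with
an appendix by J.-L. Colliot-Th\'el\`ene, J. Reine Angew. Math. 366 (1986),
142--183.

[KY] W. Kim and K. Yeon, {\it On systems of quadratic forms in many
variables}, (2026), arXiv:2611.40098.

[Kn] M. Kneser, {\it Klassenzahlen indefiniter quadratischer Formen in drei
oder mehr Ver\"anderlichen}, Arch. Math. 7 (1956), 323--332.

[Ko] J. Koll\'ar, {\it Rationally connected varieties over local fields}, Ann.
of Math. 150 (1999), 357--367.

[L] D. B. Leep, {\it The $u$-invariant of $p$-adic function fields}, J. Reine
Angew. Math. 679 (2013), 65--73.

[OM] O. T. O'Meara, {\it Introduction to quadratic forms}, Springer (1963).

[PS1] R. Parimala and V. Suresh, {\it The $u$-invariant of the function fields
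of $p$-adic curves}, Ann. of Math. 172 (2010), 1391--1405.

[PS2] R. Parimala and V. Suresh, {\it Period-index and $u$-invariant questions
for function fields over complete discretely valued fields}, Invent. Math. 197
(2014), 215--235.

[PR] V. Platonov and A. Rapinchuk, {\it Algebraic groups and number theory},
Academic Press (1994).

[RM] S. L. Rydin Myerson, {\it Quadratic forms and systems of forms in many
variables}, Invent. Math. 213 (2018), 205--235.

\end{document}
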